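# On the conformal gauge of right-angled buildings over subdivided graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the boundaries of the hyperbolic graph products of finite groups whose nerve is the barycentric subdivision of a graph $\Lambda$. We express their Ahlfors regular conformal dimension as the critical exponent of a self-map of a finite dimensional cone. When $\Lambda$ is a polygon, these groups are lattices in Fuchsian buildings, the classical examples in which the conformal dimension is attained. We prove that when $\Lambda$ is the 1-skeleton of a simple polyhedron it is never attained, for any choice of vertex groups of order at least three. The same holds whenever $\Lambda$ contains a triangle of trivalent vertices. The obstruction is an intermediate value argument and uses no symmetry.

**Keywords:** conformal gauge, conformal dimension, attainment problem, right-angled building, Loewner space.

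## 1. Introduction

We ask when the conformal gauge of the boundary of a hyperbolic group contains a distance of least dimension. For a compact metric space $(X,d)$, let $\mathcal J_{AR}(X)$ be the set of Ahlfors regular distances quasisymmetrically equivalent to $d$, and put
$$\dim_{AR}X=\inf\{\dim_H(X,\theta):\theta\in\mathcal J_{AR}(X)\}.$$
The conformal dimension is *attained* if this infimum is a minimum.

Carrasco Piaggio [Ca] showed that $\dim_{AR}X$ is the critical exponent of the combinatorial modulus. His theorem produces a regular distance of every larger dimension, and leaves open what happens at the critical exponent itself. For groups this is the decisive case. By Bonk and Kleiner [BK], a boundary which attains a conformal dimension greater than one is quasisymmetric to a Loewner space. This happens for uniform lattices in rank one Lie groups and in Fuchsian buildings [Bo1, Bo2, BP1]. Kleiner [Kl] conjectured that it is a much more general phenomenon.

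The classical obstruction to attainment is a porous subset of full conformal dimension, as in the amalgams of [BP2]. Anttila and Eriksson-Bique [AE] disproved Kleiner's conjecture with self-similar limits of graphs, in which such a subset comes from an edge carrying exactly zero current. For symmetric Laakso-type spaces this is the only obstruction [AER]. The standard Sierpiński carpet was recently shown not to attain its conformal dimension [CJQ, WWZ].

We describe an obstruction which is specific to groups. It depends only on the shape of the nerve, and it is unaffected by the numerical parameters.

Let $\Lambda=(V,E)$ be a finite simple 2-connected graph. For each $s\in V\sqcup E$ choose a finite group $G_s$ of order $q_s+1\ge3$. Let $G$ be the quotient of their free product by the relations $[G_v,G_\varepsilon]=1$, for $v$ an endpoint of $\varepsilon$. It is a one-ended hyperbolic group, and a uniform lattice in a thick right-angled building.

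Let $W_V$ be the free product of groups of order two indexed by $V$, and let $T$ be its Cayley tree. An edge $\varepsilon=uv$ of $\Lambda$ defines a line $e_\varepsilon=\langle u,v\rangle$ in $T$. A *wire of type* $\varepsilon$ is a coset $\ell=te_\varepsilon$. It is *born at* $t$ if $t$ is its shortest element, and then we put
$$q_\ell=q_tq_\varepsilon,$$
where $q_t$ is the product of the $q_v$ over the letters of $t$. We orient each wire and write $\Delta_\ell h=h(\ell^+)-h(\ell^-)$ for a function $h$ on $\partial T$. For $c\in[0,\infty)^E$, we write $c_\ell$ for the coordinate of $c$ at the type of $\ell$. Define $R_p:[0,\infty)^E\to[0,\infty)^E$ by
$$R_p(c)_\varepsilon=\inf\Big\{\sum_{\ell\ne e_\varepsilon}c_\ell\, q_\ell\,|\Delta_\ell h|^p:\ h\text{ locally constant on }\partial T,\ \Delta_{e_\varepsilon}h=1\Big\}.$$
Each of these sums has finitely many nonzero terms. The map $R_p$ is order preserving and homogeneous of degree one.

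**Theorem 1.1.** *For $p>1$ the following are equivalent:*

1. $p>\dim_{AR}\partial G$;
2. $R_p^k(\mathbf 1)\to0$ *as* $k\to\infty$;
3. $\|R_p^k(\mathbf 1)\|_\infty<1$ *for some* $k$.

For example, let $\Lambda$ be an $n$-cycle and $q_s\equiv q$. The wires are then in series. With $x=q^{-1/(p-1)}$, the equation $R_p(\mathbf1)=\mathbf1$ becomes $x^2-2(n-1)x+1=0$. This gives Bourdon's value $1+\log q/\operatorname{arccosh}(n-1)$ [Bo1].

We say that $\Lambda$ *reduces to a simple polyhedron* if $V$ has a partition into classes with the following two properties.

- Collapsing each class to a point and deleting the loops gives the 1-skeleton of a simple convex polyhedron $P\subset\mathbb R^3$. In particular, exactly three edges leave each class.
- The vertices of some face $\varphi$ of $P$ are classes with one element.

Nothing is assumed about the graphs spanned by the other classes. Our main result is the following.

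**Theorem 1.2.** *If $\Lambda$ reduces to a simple polyhedron, then for every choice of the groups $G_s$ the conformal dimension of $\partial G$ is not attained.*

By Tyson's theorem [Ty], $\partial G$ is then not quasisymmetric to a $Q$-regular $Q$-Loewner space, for any $Q>1$.

**Corollary 1.3.** *The conformal dimension of $\partial G$ is not attained, whatever the groups $G_s$, in each of the following cases:*

1. *$\Lambda$ is the 1-skeleton of a simple polyhedron;*
2. *$\Lambda$ contains a triangle whose vertices have degree three.*

*The second case includes a proportion $1-e^{-4/3}-o(1)$ of the cubic graphs on $2n$ vertices, which is more than 73% for large $n$.*

In the second case, one collapses the complement of the triangle and obtains a tetrahedron. The last assertion holds because a random cubic graph is asymptotically almost surely 3-connected, and its number of triangles is asymptotically Poisson with mean $4/3$ [Wo].

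Here is the idea of the proof of Theorem 1.2. Suppose that the conformal dimension is attained, and use one wire as a battery. We first show that any two neighbouring wires must carry comparable currents. Since $G$ is a group, every wire can play the role of the battery. We then fix a wire $f$ and move the battery along a curve in the boundary. The normalized current through $f$ varies continuously and changes sign. It therefore takes arbitrarily small values, which is a contradiction.

Several ingredients come from earlier work. The passage from a building to a weighted apartment is used by Clais [Cl]. The principle that an optimal distance must come from a harmonic function is due to Kajino and Murugan [KM] and to Murugan and Shimizu [MS]. The finite approximations of our network are the Whitehead graphs of [CM], and the contraction in Lemma 3.5 is in the spirit of Birkhoff [Bi].

These results do not settle the attainment problem for arbitrary hyperbolic groups, or for the Menger sponge. We also do not decide which of these boundaries have the combinatorial Loewner property of [BoK]. For some parameters a porous subset of full conformal dimension may exist. The proof applies whether or not it does.

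### 1.1. Outline of the paper

In Section 2 we decompose the boundary of an apartment into cells with two terminals, and we prove Theorem 1.1. In Section 3.1 we derive a necessary condition for attainment, valid for every $\Lambda$. The rest of Section 3 shows that this condition fails under the hypothesis of Theorem 1.2.

### 1.2. Notations and some standard facts

We write $A\lesssim B$ if $A\le KB$ for a constant $K$ independent of scale and position, and $A\asymp B$ if also $B\lesssim A$. We refer to [Da, Cap] for right-angled Coxeter groups and buildings.

Let $W\supset W_V$ be the right-angled Coxeter group obtained by taking every $G_s$ of order two. We give $G$ the word metric of the generating set $\bigcup_sG_s$, and $W$ its usual word metric. The map $\pi:G\to W$ replaces each syllable of a reduced word by its type. It is 1-Lipschitz and preserves lengths. The fibre over $w$ has $q_w$ elements, where $q_w$ is the product of the $q_s$ over a reduced word for $w$.

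We fix visual metrics $d\asymp a^{-(\cdot|\cdot)}$ on $\partial G$ and $\partial W$, with the same parameter $a>1$. Then $\pi$ extends to a Lipschitz map $\partial G\to\partial W$.

Put $Q=\dim_{AR}\partial G$. An induced cycle of $\Lambda$ generates a convex subgroup which is a lattice in a thick Fuchsian building. Hence $Q>1$ by [Bo2].

The space $\partial G$ is connected, locally connected and approximately self-similar. Let $\mathcal U_n$ be its covering by the balls of radius $a^{-n}$ centred on a maximal $a^{-n}$-separated set. Let $\operatorname{Mod}_p(\delta,n)$ be the infimum of $\sum_{B\in\mathcal U_n}\rho(B)^p$ over the functions $\rho\ge0$ such that $\sum_{B\cap\gamma\neq\emptyset}\rho(B)\ge1$ for every curve $\gamma$ of diameter at least $\delta$. By [Ca, Corollary 3.14], for small $\delta>0$,
$$Q=\inf\{p:\operatorname{Mod}_p(\delta,n)\to0\text{ as }n\to\infty\}.\tag{1.1}$$

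## 2. The boundary as a network

### 2.1. Cells

A wall of $W$ of type $\varepsilon\in E$ runs between two parallel lines $xe_\varepsilon$ and $x\varepsilon e_\varepsilon$. Its limit set therefore consists of two points. The walls whose type lies in $E$ are pairwise disjoint, and they cut $W$ into the cosets of $W_V$.

Consider such a wall and the half-space which it bounds and which does not contain $1$. Let $w$ be the point of this half-space nearest to $1$. Every point of the half-space is joined to $1$ by a geodesic through $w$. The limit set $X_w$ of the half-space is a *cell of type* $\varepsilon$, and we often call it simply $w$. The two ends of $we_\varepsilon$ are its *terminals*. They are the only points that $X_w$ shares with the limit set of the opposite half-space. Thus the set $X_w^\circ$ obtained by removing them is open in $\partial W$.

Each wire $\ell\neq e_\varepsilon$, of type $\varepsilon'$ and born at $t$, defines a *child* of $w$. It is the cell
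$$w\ast\ell:=wt\varepsilon',\qquad\text{and}\qquad q_{w\ast\ell}=q_wq_\ell .$$
Its terminals are the points $w\ell^\pm$. The cell $X_w$ is the union of the Cantor set $w\partial T$ and of its children. The children are pairwise disjoint, since distinct wires have distinct ends, and they meet $w\partial T$ only in their terminals. The same description applies to $X_1:=\partial W$, which has one child for every wire.

The diameter of $X_w$ and the distance between its terminals are both comparable to $a^{-|w|}$. Moreover, $X_w^\circ$ contains a ball of radius comparable to $a^{-|w|}$. As its centre we may take $z_w=wz$, where $z\in\partial T$ is a fixed point which is not an end of any $e_\varepsilon$. Indeed, a ray from $1$ through $w$ to $z_w$ moves linearly away from the opposite half-space, starting a bounded time after passing $w$.

An arc *crosses* a cell if it has a subarc in that cell joining the two terminals.

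**Lemma 2.1.** *Let $\sigma\subset X_w$ be an arc with endpoints $wx,wy\in w\partial T$, and let $h$ be locally constant on $\partial T$. Then $|h(x)-h(y)|\le\sum|\Delta_\ell h|$, where the sum is over the children $w\ast\ell$ crossed by $\sigma$.*

*Proof.* Transport $h$ to $w\partial T$. Remove from $X_w$ the finitely many sets $X^\circ_{w\ast\ell}$ with $\Delta_\ell h\ne0$, and call the remainder $Y$. Extend $h$ to $Y$ by a constant on each remaining child. The diameters of the children tend to zero, so the extension has finitely many level sets, all closed. It is therefore locally constant. Since $\sigma$ visits each terminal at most once, it consists of finitely many subarcs in $Y$, separated by crossings of distinct removed children. ∎

**Lemma 2.2.** *For every $\delta>0$ there is a finite set $\mathcal F$ of cells with the following property. If $\gamma\subset\partial G$ is a curve of diameter at least $\delta$, then $\pi(\gamma)$ contains an arc which crosses a member of $\mathcal F$.*

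*Proof.* We first check that the fibres of $\pi:\partial G\to\partial W$ are totally disconnected. A wall of the building cuts $G$ into finitely many convex wings, whose limit sets meet only in the limit set of the wall. Let $\xi\ne\xi'$ lie in $\pi^{-1}(z)$. A geodesic between them crosses infinitely many walls. The map $\pi$ sends walls onto walls, finitely many to one, and $z$ lies in the limit sets of only finitely many walls of $W$. So one of the walls crossed has limit set disjoint from $\pi^{-1}(z)$. Its wings partition the fibre into closed sets which separate $\xi$ from $\xi'$.

By taking Hausdorff limits of continua, we find $\delta'>0$ such that $\operatorname{diam}\gamma\ge\delta$ implies $\operatorname{diam}\pi(\gamma)\ge\delta'$. Then $\pi(\gamma)$ contains an arc of diameter at least $\delta'$.

Let $\mathcal F_0$ consist of $X_1$ and the cells of diameter at least $\delta'/4$, and put $N=\#\mathcal F_0$. For each $w\in\mathcal F_0$, partition $w\partial T$ into finitely many open and closed parts of diameter less than $\delta'/(4N)$. Let $\mathcal F$ be the finite set of children of these $w$ whose terminals lie in different parts.

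Suppose that an arc $\sigma$ crosses no member of $\mathcal F$. By Lemma 2.1, if $w\in\mathcal F_0$, then a subarc of $\sigma$ contained in $X_w$ meets at most one part of $w\partial T$. Let $X_w$ be the smallest cell containing $\sigma$, allowing $X_1$. Then $\sigma$ contains a point $x\in w\partial T$.

Follow $\sigma$ from $x$ to another of its points $y$. Either $y\in w\partial T$, or the final portion of this subarc runs inside a child, starting from one of its terminals. In the second case we repeat the argument in that child, until we leave $\mathcal F_0$. This gives
$$d(x,y)<N\frac{\delta'}{4N}+\frac{\delta'}4=\frac{\delta'}2 .$$
Hence $\operatorname{diam}\sigma<\delta'$. ∎

### 2.2. Averaging over apartments

Given a distance $\bar\theta$ on $\partial W$, we write $\bar\theta(w)$ for the distance between the terminals of the cell $w$.

**Lemma 2.3.** *Let $\theta\in\mathcal J_{AR}(\partial G)$ have dimension $\alpha$. There are a distance $\bar\theta$ on $\partial W$, quasisymmetrically equivalent to $d$, and a constant $K_0$ such that*
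$$\sum_{w\in\mathcal A}q_w\bar\theta(w)^\alpha\le K_0\tag{2.1}$$
*for every family $\mathcal A$ of cells none of which contains another.*

*Proof.* For each wall of $W$, of type $s$, choose independently a uniformly distributed element of $G_s\setminus\{1\}$. Let $\iota(w)$ be the product of the elements chosen for the walls crossed by a geodesic from $1$ to $w$, taken in order. Two such geodesics differ by commutations, so $\iota$ is well defined. We have $\pi\iota=\mathrm{id}$, and $\iota(w)$ is uniformly distributed in $\pi^{-1}(w)$.

The map $\iota$ is 1-Lipschitz and has the 1-Lipschitz left inverse $\pi$. It is therefore an isometric embedding fixing $1$, and its extension to the boundary is bi-Lipschitz with a uniform constant. Put
$$\bar\theta(x,y)=\mathbb E\,\theta(\iota x,\iota y).$$
The distances being averaged are quasisymmetric to $d$ with a common distortion function, so the same is true of $\bar\theta$.

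Let $\mu$ be the regular measure of $\theta$. Choose $r\asymp a^{-|w|}$ so small that $B_d(\iota z_w,r)\subset\pi^{-1}(X_w^\circ)$ for every $\iota$. Jensen's inequality, quasisymmetry and regularity give
$$\bar\theta(w)^\alpha\lesssim\mathbb E\,\mu\big(B_d(\iota z_w,r)\big)=\int_{\pi^{-1}(X_w^\circ)}\mathbb P\big(d(\iota z_w,\xi)<r\big)\,d\mu(\xi).$$
If $d(\iota z_w,\xi)<r$, then $\iota(w)$ lies at bounded distance from the point of length $|w|$ on a fixed ray to $\xi$. This event has probability $\lesssim1/q_w$. Thus $q_w\bar\theta(w)^\alpha\lesssim\mu(\pi^{-1}(X_w^\circ))$. For $w\in\mathcal A$ these sets are disjoint, and (2.1) follows. ∎

**Lemma 2.4.** *Let $\bar\theta$ be as in Lemma 2.3 and let $p\geq\alpha$. Let $w$ be a cell of type $\varepsilon$, and put $y_\ell=\bar\theta(w\ast\ell)/\bar\theta(w)$ for $\ell\neq e_\varepsilon$. There are locally constant functions $h_n$ with $\Delta_{e_\varepsilon}h_n=1$, and numbers $D_\ell$ with $|D_\ell|\le y_\ell$, such that*
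$$\sum_{\ell\ne e_\varepsilon}q_\ell|\Delta_\ell h_n-D_\ell|^p\to0 .$$
*In particular, for every $c\in[0,\infty)^E$,*
$$R_p(c)_\varepsilon\,q_w\bar\theta(w)^p\le\sum_{\ell\neq e_\varepsilon}c_\ell\,q_{w\ast\ell}\,\bar\theta(w\ast\ell)^p.\tag{2.2}$$

*Proof.* Put $h(x)=\bar\theta(we_\varepsilon^-,wx)/\bar\theta(w)$ and $D_\ell=\Delta_\ell h$. Then $\Delta_{e_\varepsilon}h=1$ and $|D_\ell|\le y_\ell$. By (2.1), $\sum q_\ell y_\ell^p<\infty$.

For $t\in T$ with $|t|=n$, let $Z_t\subset\partial T$ be the set of infinite words beginning with $t$. Let $h_n$ be equal on $Z_t$ to one of the values of $h$ on $Z_t$. Choose a wire $\ell(t)$ born at $t$. By quasisymmetry, the oscillation of $h$ on $Z_t$ is $\lesssim y_{\ell(t)}$.

If $\ell$ is born at depth at least $n$, then $\Delta_\ell h_n=0$. Otherwise $\ell$ passes through two vertices $t,t'$ of depth $n$, and
$$q_\ell|\Delta_\ell h_n-D_\ell|^p\lesssim q_{\ell(t)}y_{\ell(t)}^p+q_{\ell(t')}y_{\ell(t')}^p.$$
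Each vertex lies on $\#E$ wires. The total error is therefore bounded by a multiple of a tail of the series $\sum q_\ell y_\ell^p$. Finally $\Delta_{e_\varepsilon}h_n\to1$, and we normalize. ∎

### 2.3. Proof of Theorem 1.1

Suppose $p>Q$. Choose $\theta\in\mathcal J_{AR}(\partial G)$ of dimension $\alpha<p$, and a cell $w$ of type $\varepsilon$. Iterating (2.2) and using (2.1), we get
$$R_p^k(\mathbf1)_\varepsilon\,q_w\bar\theta(w)^p\le\sum_{w'}q_{w'}\bar\theta(w')^p\le K_0\max_{w'}\bar\theta(w')^{p-\alpha},$$
where $w'$ runs over the $k$-th generation of descendants of $w$. The right side tends to zero. So (1) implies (2), and (2) clearly implies (3).

Assume (3). We compose almost optimal functions in the definition of $R_p$ over $k$ generations, and apply Lemma 2.1 at each generation. For each cell $w$ we obtain numbers $y(w,w')\ge0$, indexed by its $k$-th generation descendants $w'$. Only finitely many are nonzero, they depend only on the type of $w$ and on $w^{-1}w'$, and they satisfy the following two properties.

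- An arc which crosses $w$ crosses descendants $w'$ with $\sum y(w,w')\ge1$.
- We have $\sum_{w'}q_{w'}y(w,w')^p\le\lambda q_w$, for a constant $\lambda<1$.

The sums are finite. After increasing $\lambda<1$, the second property therefore also holds for some exponent $p_1\in(1,p)$.

Fix $\delta$ as in (1.1) and a large integer $n$. Give the weight $y=1$ to each cell of the family $\mathcal F$ of Lemma 2.2. As long as a weighted cell $w$ has $|w|<n$, replace it by its descendants $w'$ with $y(w,w')>0$, and multiply the weight by $y(w,w')$. The process ends with a finite weighted family, counted with bounded multiplicity. Its cells satisfy $n\le|w|\le n+m$ for a fixed $m$, and
$$\sum q_wy(w)^{p_1}\lesssim\lambda^{n/m}.$$

For $B\in\mathcal U_n$, let $\rho(B)$ be the sum of the weights of the final cells which meet $\pi(B)$. By Lemma 2.2 and the first property, $\rho$ is admissible for the curves of diameter at least $\delta$.

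Each $\pi(B)$ meets a bounded number of final cells. Conversely, a final cell $w$ meets $\pi(B)$ for at most $\lesssim q_w$ balls $B$. Indeed, a ray to the centre of such a ball passes through an element $g$ of length $n$ with $\pi(g)$ at bounded distance from $w$. There are $\lesssim q_w$ such elements, and each accounts for a bounded number of balls.

Hence $\operatorname{Mod}_{p_1}(\delta,n)\lesssim\lambda^{n/m}$. By (1.1), $Q\le p_1<p$. ∎

## 3. Attainment and currents

From now on $Q'=Q/(Q-1)$.

### 3.1. A necessary condition

A *flow* assigns a real number $j_\ell$ to each oriented wire, changing sign with the orientation, and satisfies Kirchhoff's law: for every oriented edge of $T$, the sum of the $j_\ell$ over the wires through that edge, oriented in its direction, is zero. Equivalently, $\sum_\ell j_\ell\Delta_\ell h=0$ for every locally constant $h$.

Let $C\in(0,\infty)^E$ satisfy $R_Q(C)\ge C$, and put $\kappa_\ell=(C_\ell q_\ell)^{1-Q'}$. The *current with source* $e_\varepsilon$ is the flow $j^\varepsilon$ which minimizes the energy
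$$\sum_{\ell\ne e_\varepsilon}\kappa_\ell|j_\ell|^{Q'}$$
among the flows with $j_{e_\varepsilon}=1$. By the Hahn–Banach theorem and Hölder's inequality, the minimum exists and equals $R_Q(C)_\varepsilon^{1-Q'}$. The minimizer is unique by strict convexity.

**Proposition 3.1.** *If the conformal dimension of $\partial G$ is attained, then there are $C\in(0,\infty)^E$ with $R_Q(C)\ge C$, and a constant $K$, such that*
$$|j^\varepsilon_{f'}|\le K|j^\varepsilon_f|\tag{3.1}$$
*for every $\varepsilon$ and all wires $f,f'\neq e_\varepsilon$ born at equal or adjacent vertices. In particular, no $j^\varepsilon_f$ is zero.*

*Proof.* Let $\bar\theta$ be given by Lemma 2.3 with $\alpha=Q$. Put $s(w)=q_w\bar\theta(w)^Q$, and write $C_w$ for the coordinate of a vector $C$ at the type of $w$. By quasisymmetry,
$$\text{every cell }w\text{ has, for each type, a child }w'\text{ of that type with }s(w')\gtrsim s(w).\tag{3.2}$$

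*The vector $C$.* By (2.1) and (2.2), the sequence $R_Q^k(\mathbf1)$ is bounded. By Theorem 1.1, each of its terms has norm at least one. Its coordinatewise upper limit $C$ is thus finite and nonzero. For $\eta>0$ we have $R_Q^k(\mathbf 1)\le C+\eta\mathbf1$ for large $k$, so $C\le R_Q(C+\eta\mathbf1)$. Each coordinate of $R_Q$ is an infimum of linear forms. Letting $\eta\to0$, we get $C\le R_Q(C)$. By (2.2),
$$C_ws(w)\le\sum_{w'\text{ child of }w}C_{w'}s(w').\tag{3.3}$$

*Positivity.* Suppose that $C_{\varepsilon_0}=0$. Start from a cell with $C_w>0$, and let $\mathcal G_k$ be the set of its $k$-th generation descendants reached through types of positive coordinate only. By (3.3), $\sum_{\mathcal G_k}s$ is bounded below independently of $k$. For each cell of $\bigcup_k\mathcal G_k$, choose a child of type $\varepsilon_0$ as in (3.2). None of these children contains another, and the sum of $s$ over them is infinite. This contradicts (2.1). So all coordinates of $C$ are positive.

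*Comparison of currents.* Let $w$ have type $\varepsilon$, write $j=j^\varepsilon$, and let $y_\ell$ be as in Lemma 2.4. Pairing $j$ with $h_n$ and passing to the limit gives
$$1\le\sum_{\ell\ne e_\varepsilon}|j_\ell|\,y_\ell.\tag{3.4}$$
There is a constant $K_1$, independent of $w$, such that $y_{f'}\le K_1y_f$ and $\kappa_f\le K_1\kappa_{f'}$ for all $f,f'$ as in the statement. Choose $K>1$ with $K^{Q'-1}\ge K_1^2$, and suppose that (3.1) fails for some $\varepsilon,f,f'$.

In (3.4), replace $|j_{f'}|$ by $|j_{f'}|-\eta$ and $|j_f|$ by $|j_f|+K_1\eta$. The inequality remains true. The derivative of the energy of these coefficients at $\eta=0$ is
$$Q'\big(K_1\kappa_f|j_f|^{Q'-1}-\kappa_{f'}|j_{f'}|^{Q'-1}\big)<0 .$$
For a fixed small $\eta$, their energy is thus strictly less than $R_Q(C)_\varepsilon^{1-Q'}$. By Hölder's inequality, (3.3) holds with an additional factor $1+\eta_0$ on the left, for every cell $w$ of type $\varepsilon$. Here $\eta_0>0$ does not depend on $w$.

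Let $S_k$ be the sum of $C_ws(w)$ over the $k$-th generation of descendants of a fixed cell. This sequence is nondecreasing by (3.3). By (3.2), for $k\geq 1$ the cells of type $\varepsilon$ contribute at least a fixed multiple of $S_{k-1}\ge S_0$ to $S_k$. So $S_{k+1}-S_k$ is bounded below by a positive constant. This contradicts (2.1), and proves (3.1).

Finally, every vertex is the birthplace of some wire other than $e_\varepsilon$. If one current vanished, then by (3.1) all currents outside $e_\varepsilon$ would vanish, contrary to Kirchhoff's law. ∎

**For the rest of the paper we assume, for a contradiction, that $\Lambda$ reduces to a simple polyhedron $P$ with distinguished face $\varphi$, and that the conclusion of Proposition 3.1 holds.**

### 3.2. Networks with three terminals

A function $F$ on $\mathbb R^N$ is *submodular* if $F(x\wedge y)+F(x\vee y)\le F(x)+F(y)$. For smooth $F$, this means that the mixed second derivatives are nonpositive. If $F$ is submodular and differentiable, then
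$$x\le y\ \text{ and }\ x_i=y_i\quad\Longrightarrow\quad\partial_iF(y)\le\partial_iF(x).\tag{3.5}$$

Let $U\subset V$ be a class, that is, a vertex of $P$. Let $T_U$ be the union of the rays from $1$ whose first letter lies in $U$. The *box* of $U$ is the set of wires with both ends in $\partial T_U$. Exactly three wires have just one end in $\partial T_U$. They are the wires $e_\varepsilon$ for the three edges $\varepsilon$ leaving $U$, and we call them the *leads*.

Given $\psi\in\mathbb R^3$, prescribe on the leads the incoming currents
$$I_1=\psi_2-\psi_3,\qquad I_2=\psi_3-\psi_1,\qquad I_3=\psi_1-\psi_2 .$$
Let $\mathcal B_U(\psi)$ be the least energy $\sum\kappa_\ell|j_\ell|^{Q'}$ of currents on the box which, together with $I$, satisfy Kirchhoff's law at every edge of $T_U$. This function is convex, even, homogeneous of degree $Q'$, and invariant under addition of constants. The next lemma says that the box behaves like a planar network.

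**Lemma 3.2.** *The function $\mathcal B_U$ is finite, differentiable and submodular.*

*Proof.* For $x\in\mathbb R^3$, let $\mathcal E(x)$ be the infimum of $\sum C_\ell q_\ell|\Delta_\ell h|^Q$, summed over the box. The infimum is over the locally constant functions $h$ on $\partial T_U$ which take the value $x_i$ at the end of the $i$-th lead. The function $\mathcal E$ is the $Q$-th power of a seminorm and is invariant under addition of constants. It is submodular because each term of the sum is. By the Hahn–Banach theorem, $\mathcal B_U/Q'$, regarded as a function of $I$, is the Legendre transform of $\mathcal E/Q$.

The null space of $\mathcal E$ is a linear sublattice containing the constants. If it contained a nonconstant vector, it would contain a coordinate vector. Then every current of finite energy would vanish on one of the leads. Now choose an edge $\varepsilon$ of $\varphi$ which is not incident to $U$. By Proposition 3.1, $j^\varepsilon$ is nonzero on all three leads, and it has finite energy on the box. So $\mathcal E$ vanishes only on the constants, and $\mathcal B_U$ is finite.

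Fix $\psi$. Add to the minimizing current for $\psi$ a current of finite energy which depends linearly on the increment of the data. This gives a differentiable majorant of $\mathcal B_U$ which touches it at $\psi$. As $\mathcal B_U$ is convex, it is differentiable at $\psi$.

To prove submodularity, mollify $\mathcal E/Q$ with an even kernel and add $\eta\sum_{i<k}(x_i-x_k)^2$. The Hessian of the resulting function has the form $\sum_{i<k}c_{ik}(x_i-x_k)^2$, with $c_{ik}>0$. By the star–triangle transformation, the dual quadratic form is
$$\frac{c_{23}I_1^2+c_{13}I_2^2+c_{12}I_3^2}{c_{12}c_{13}+c_{12}c_{23}+c_{13}c_{23}}.$$
So the Legendre transform of the regularized function has nonpositive mixed derivatives in the variables $\psi_i$. The regularized functions dominate $\mathcal E/Q$ and converge to it locally uniformly. Since $\mathcal E$ is superlinear modulo constants, their Legendre transforms converge pointwise. Hence $\mathcal B_U$ is submodular. ∎

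For a function $\psi$ on the faces of $P$, put
$$F(\psi)=\sum_{\varepsilon\text{ edge of }P}\kappa_{e_\varepsilon}|d\psi(\varepsilon)|^{Q'}+\sum_{U\text{ vertex of }P}\mathcal B_U(\psi).$$
Here $d\psi(\varepsilon)$ is the difference of the values on the two sides of $\varepsilon$, and $\mathcal B_U$ is evaluated on the three faces at $U$. We consider two kinds of *Dirichlet problem*. In the first, we minimize $F$ with prescribed values on the two faces at an edge. In the second, we prescribe the values on the three faces at a vertex. The remaining faces are called *free*. In both cases the minimizer exists and is unique, because the first sum is coercive and strictly convex in the free variables.

**Lemma 3.3.** *Let $\psi,\psi'$ solve the same Dirichlet problem with data $x\le x'$, where $x\ne x'$. Then $\psi<\psi'$ on every free face.*

*Proof.* The functions $\psi\wedge\psi'$ and $\psi\vee\psi'$ have data $x$ and $x'$. Submodularity and uniqueness give $\psi\le\psi'$.

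Suppose that $\psi(A)=\psi'(A)$ on a free face $A$. The derivative $\partial_AF$ vanishes at both $\psi$ and $\psi'$. By (3.5), the derivative of each term of $F$ is at most as large at $\psi'$ as at $\psi$, so all these inequalities are equalities. The terms of the edges of $A$ then show that $\psi=\psi'$ on every face adjacent to $A$.

The dual graph of $P$ is a 3-connected triangulation. It stays connected after removal of the two vertices of an edge, or of the three vertices of a facial triangle, and each removed vertex has a neighbour in the remainder. So equality propagates to all faces, which contradicts $x\ne x'$. ∎

The solution is homogeneous of degree one in the data, and it commutes with addition of constants. By Lemma 3.3 it is therefore 1-Lipschitz in the data for the supremum norm, and it lies between their minimum and their maximum.

### 3.3. Moving the source

Let $T_\varphi\subset T$ be the Cayley tree of the subgroup generated by the vertices of $\varphi$. A *$\varphi$-wire* is a wire $te_\varepsilon$ with $t\in T_\varphi$ and $\varepsilon$ an edge of $\varphi$.

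Let $e$ be a $\varphi$-wire of type $\varepsilon$, and let $o$ be one of its vertices. Translating $j^\varepsilon$ by $o$, we obtain the *current with source $e$ and base point $o$*. It minimizes the energy in which birthplaces and weights are measured from $o$ instead of $1$. It satisfies (3.1), with birthplaces measured from $o$.

**Lemma 3.4.** *Up to sign, this current does not depend on the choice of $o\in e$.*

*Proof.* It is enough to compare the two endpoints of an edge $\tau=(o,ov)$ of $e$. Since $v$ is trivalent, three wires pass through $\tau$, and $e$ is one of them. Every other wire lies in one of the two components of $T\setminus\tau$.

Fix the currents $I$ through $\tau$. Let $\mathcal B(I)$ be the least energy in one component, with weights measured from its endpoint on $\tau$. This function is the same for the two components, because the reflection $ovo^{-1}$ exchanges them.

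For either base point, the two components together contribute $(1+q_v^{1-Q'})\mathcal B(I)$ to the energy. The two wires through $\tau$ other than $e$ also have the same weights for both base points. So the minimizing $I$ is the same. It determines the current in each component, since multiplying all the weights in a component by a constant does not change the minimizer there. ∎

Let $j$ be the current with source a $\varphi$-wire $e$, and let $t\in T_\varphi$. If $\varepsilon=uv$, we identify the direction from $u$ to $v$ with the direction of the wire $te_\varepsilon$ from $tu$ to $tv$. By Kirchhoff's law, the currents in the wires $te_\varepsilon$, for $\varepsilon$ an edge of $P$, form a circulation on the 1-skeleton of $P$.

This circulation has a unique *stream function* $\psi_t$ on the faces of $P$ with $\psi_t(\varphi)=0$. This means that the current along an edge is the value on its left minus the value on its right. We use one orientation of $\partial P$ when $|t|$ is even, and the opposite one when $|t|$ is odd.

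Let $\tau=(t,tv)$ be an edge of $T_\varphi$, and let $\varphi,A,B$ be the faces at $v$. On the three edges at $v$, the circulations associated with $t$ and $tv$ are opposite. By our orientation convention, $\psi_t$ and $\psi_{tv}$ therefore agree on $\varphi,A,B$. We call
$$x(e,\tau)=(\psi_t(A),\psi_t(B))$$
the *state* of $e$ at $\tau$.

Fix a base point $o\in e$. At a vertex $t$, each wire either is $te_\varepsilon$ for an edge $\varepsilon$ of $P$, or lies in the translate by $t$ of exactly one box. The minimality of $j$ thus has two consequences.

**(a)** With a suitable choice of the sign of $j$, the function $\psi_o$ solves the Dirichlet problem at the edge which is the type of $e$. The data are $0$ on $\varphi$ and $1$ on the other face. This choice of sign is the same for all $o\in e$, and we adopt it.

**(b)** If $\tau=(t,tv)$ is directed away from $o$, then $\psi_{tv}$ solves the Dirichlet problem at $v$, with data $0$ on $\varphi$ and $x(e,\tau)$ on $A,B$. Indeed, on the wires lying beyond $\tau$, the weights measured from $o$ are a constant multiple of those measured from $tv$.

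By Lemma 3.3 and homogeneity, there is $c\in(0,1)$ with the following properties. In (a), we have $c\le\psi_o<1$ on the free faces. In (b), if the state is nonnegative with maximum $M$, then
$$cM\le\psi_{tv}\le M\quad\text{on the free faces.}\tag{3.6}$$

**Lemma 3.5.** *Every state is positive, and the ratio of its two coordinates lies in $[c,1/c]$. Moreover, there is a sequence $\omega_n\to0$ with the following property. Let $\tau_0,\dots,\tau_n$ be a geodesic edge path in $T_\varphi$, and let $e,e'$ be $\varphi$-wires through $\tau_0$. Then the ratios of the coordinates of $x(e,\tau_n)$ and of $x(e',\tau_n)$ differ by a factor of at most $1+\omega_n$.*

*Proof.* The first assertion holds at the edges incident to $o$, by (a). Suppose it holds at an edge $\tau=(t,tv)$ directed away from $o$, where the state has maximum $M$. By (3.6), $\psi_{tv}$ lies in $[cM,M]$ on all faces other than $\varphi$. So the assertion holds at the following edges.

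For the second assertion, take the initial vertex of $\tau_0$ as the base point of both wires. Lemma 3.4 allows this. Let $x_i,x_i'$ be the two states at $\tau_i$, and let $\alpha_i\le\beta_i$ be the two coordinatewise ratios $x'_i/x_i$. We have $\beta_0/\alpha_0\le c^{-2}$, and we must show that $\beta_n/\alpha_n\to1$ uniformly.

If $\alpha_i=\beta_i$, the states remain proportional from then on. Otherwise $\alpha_ix_i\le x_i'\le\beta_ix_i$, and neither inequality is an equality of vectors. By Lemma 3.3, the ratio of the two solutions lies strictly between $\alpha_i$ and $\beta_i$ on each free face.

Let $v\ne v'$ be the labels of $\tau_i$ and $\tau_{i+1}$. Two vertices of $P$ lie on at most two common faces, and $\varphi$ contains both $v$ and $v'$. So at least one of the two faces which define the state at $\tau_{i+1}$ is free for the problem at $v$. Therefore
$$\beta_{i+1}/\alpha_{i+1}<\beta_i/\alpha_i .$$
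Up to scaling, the states range over a compact set. There are finitely many transition maps, and they are continuous. For each $\eta>0$, the ratio $\beta_i/\alpha_i$ thus decreases by a definite amount at each step, as long as it is at least $1+\eta$. ∎

### 3.4. Proof of Theorem 1.2

Fix a vertex $v$ of $\varphi$. Let $\varphi,A,B$ be the faces at $v$, and let $\tau=(1,v)$. For a $\varphi$-wire $e$, let $r(e)$ be the ratio $\psi_1(A)/\psi_1(B)$ of the coordinates of its state at $\tau$.

Let $e_A$ and $e_B$ be the two $\varphi$-wires through $\tau$. Their types are the edges $\varphi\cap A$ and $\varphi\cap B$. Applying (a) with base point $1$, we get
$$r(e_A)>1>r(e_B).$$

Let $T^-$ be the component of $T_\varphi\setminus\tau$ which contains $1$. We claim that for every $n\geq1$ there is a finite chain of $\varphi$-wires from $e_A$ to $e_B$ in which any two consecutive wires share an edge of $T^-$ lying $n$ steps from $\tau$.

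Indeed, suppose that two distinct $\varphi$-wires share an edge $(t,tu)$, where $t$ is the endpoint farther from the vertex $v$ of $T$. They are $te_\varepsilon$ and $te_{\varepsilon'}$, where $\varepsilon,\varepsilon'$ are the two edges of $\varphi$ at $u$. Going around $\varphi$ from $\varepsilon$ to $\varepsilon'$ without passing through $u$, we join them by a chain of wires through $t$. Consecutive wires of this chain share edges $(t,tu')$ with $u'\ne u$, which lie one step farther from $\tau$. Starting from the pair $e_A,e_B$ and the edge $\tau$, the claim follows by induction.

By Lemma 3.5, $r$ changes by a factor of at most $1+\omega_n$ between consecutive wires of the chain. Since it starts above $1$ and ends below $1$, some wire $e$ of the chain satisfies
$$1\le r(e)\le1+\omega_n.$$
Choose a base point $o\in e\cap T^-$, and let $j$ be the corresponding current.

Let $f$ be the third wire through $\tau$, whose type is the edge $A\cap B$. It is not a $\varphi$-wire. The other endpoint of the edge $A\cap B$ does not lie on $\varphi$, so $f$ meets $T_\varphi$ only in $\tau$. Seen from $o$, the wire $f$ is therefore born at the vertex $1$. Its current satisfies
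$$|j_f|=\psi_1(A)-\psi_1(B)\le\omega_n\,\psi_1(A).$$

Now let $\varepsilon'$ be an edge of $\varphi$ which does not contain $v$, and put $f'=ve_{\varepsilon'}$. This wire lies entirely beyond $\tau$, so $f'\neq e$. Seen from $o$, it is born at the vertex $v$. Two faces of $P$ share at most one edge, so the face on the other side of $\varepsilon'$ is neither $A$ nor $B$. It is thus free for the Dirichlet problem at $v$, and (3.6) gives
$$|j_{f'}|\ge c\,\psi_1(A).$$

The wires $f$ and $f'$ are born at adjacent vertices, and $\psi_1(A)>0$. So (3.1) yields $c\le K\omega_n$ for every $n$. This is impossible, since $\omega_n\to0$. The conclusion of Proposition 3.1 therefore fails, and the conformal dimension of $\partial G$ is not attained. ∎

## References

- **[AE]** R. Anttila, S. Eriksson-Bique, *On constructions of fractal spaces using replacement and the combinatorial Loewner property*, arXiv:2406.08062.
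- **[AER]** R. Anttila, S. Eriksson-Bique, L. Rainio, *Conformal dimension and its attainment on self-similar Laakso-type fractal spaces*, arXiv:2601.14241.
- **[Bi]** G. Birkhoff, *Extensions of Jentzsch's theorem*, Trans. Amer. Math. Soc. 85 (1957).
- **[BK]** M. Bonk, B. Kleiner, *Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary*, Geom. Topol. 9 (2005).
- **[Bo1]** M. Bourdon, *Immeubles hyperboliques, dimension conforme et rigidité de Mostow*, Geom. Funct. Anal. 7 (1997).
- **[Bo2]** M. Bourdon, *Sur les immeubles fuchsiens et leur type de quasi-isométrie*, Ergodic Theory Dynam. Systems 20 (2000).
- **[BoK]** M. Bourdon, B. Kleiner, *Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups*, Groups Geom. Dyn. 7 (2013).
- **[BP1]** M. Bourdon, H. Pajot, *Poincaré inequalities and quasiconformal structure on the boundary of some hyperbolic buildings*, Proc. Amer. Math. Soc. 127 (1999).
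- **[BP2]** M. Bourdon, H. Pajot, *Cohomologie $\ell_p$ et espaces de Besov*, J. Reine Angew. Math. 558 (2003).
- **[Ca]** M. Carrasco Piaggio, *On the conformal gauge of a compact metric space*, arXiv:1204.3309.
- **[Cap]** P.-E. Caprace, *Automorphism groups of right-angled buildings: simplicity and local splittings*, Fund. Math. 224 (2014).
- **[CJQ]** H. Chen, H. Jiao, H. Qiu, *Non-attainment of the Ahlfors regular conformal dimension of the Sierpiński carpet*, arXiv:2612.23835.
- **[Cl]** A. Clais, *Combinatorial modulus on boundary of right-angled hyperbolic buildings*, Anal. Geom. Metr. Spaces 4 (2016).
- **[CM]** C. Cashen, N. Macura, *Line patterns in free groups*, Geom. Topol. 15 (2011).
- **[Da]** M. Davis, *The geometry and topology of Coxeter groups*, Princeton University Press, 2008.
- **[Kl]** B. Kleiner, *The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity*, Proc. ICM 2006, Vol. II.
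- **[KM]** N. Kajino, M. Murugan, *On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions*, Invent. Math. 231 (2023).
- **[MS]** M. Murugan, R. Shimizu, *First-order Sobolev spaces, self-similar energies and energy measures on the Sierpiński carpet*, Comm. Pure Appl. Math. (2025).
- **[Ty]** J. Tyson, *Quasiconformality and quasisymmetry in metric measure spaces*, Ann. Acad. Sci. Fenn. Math. 23 (1998).
- **[Wo]** N. Wormald, *Models of random regular graphs*, in Surveys in Combinatorics 1999, Cambridge University Press.
- **[WWZ]** Q. Wang, Y. Wen, Y. Zhou, *The standard Sierpiński carpet does not attain its Ahlfors regular conformal dimension*, arXiv:2612.40563.
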